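\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\del}{\partial}
\newcommand{\N}{\nabla}
\newcommand{\FF}{\mathcal F}
\newcommand{\TT}{\mathcal T}
\newcommand{\PP}{\mathcal P}
\newcommand{\KK}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\newcommand{\NN}{\mathcal N}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\left\langle #1 \right\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Stability, nonuniqueness, and harmonic map flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using the notion of $\FF$-stability from \cite{CM,KS}, we show that harmonic map flow from a closed three-manifold can fail to have a unique continuation past its first singularity for an open set of smooth initial data. Each such initial map has two global solutions which are smooth away from one point of spacetime and satisfy the local energy identity and the monotonicity formula. Thus Struwe's uniqueness question has a negative answer for smooth data, and also for generic smooth data. The proof rests on an $\FF$-stable shrinker whose asymptotic cone is shared by two stable expanders.
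\end{abstract}

\maketitle

\section{Introduction}

In \cite{KS} Kelleher and Streets, following Colding and Minicozzi \cite{CM}, studied the shrinking solitons of Yang-Mills flow as critical points of a Gaussian weighted energy. The second variation of this energy always has negative directions, produced by moving the singular point in space and time. A soliton is $\FF$-stable when there are no others, and these are the singularities that one expects to survive perturbation. In this paper we apply this idea to a different problem, the uniqueness of harmonic map flow
\begin{equation}\label{flow}
\del_t u=\TT(u),\qquad u:X\times[0,\infty)\to N.
\end{equation}
Here $X$ and $N$ are closed Riemannian manifolds and $\TT$ is the tension field.

We begin with some history. For $\dim X=2$, Struwe \cite{Struwe85} constructed global weak solutions, and Freire \cite{Freire} proved uniqueness among solutions with nonincreasing energy. For $\dim X\geq3$, Struwe \cite{Struwe88} found a monotonicity formula, and Chen and Struwe \cite{ChenStruwe} constructed global weak solutions which obey it. Weak solutions in general are not unique \cite{Coron,BCGS}, and Struwe asked whether the monotonicity formula restores uniqueness (see \cite{StruweGEP} and the discussion in \cite{GR,GGM}). In \cite{GR} Germain and Rupflin showed that it does not when the initial map is a discontinuous cone. Next, in \cite{GGM}, Germain, Ghoul and Miura found singular equivariant data with two stable solutions, both satisfying the local energy inequality.

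These results do not decide whether a flow which starts out smooth can lose uniqueness, since they do not show that the bad cones arise from smooth data. A mechanism for this, namely a shrinker followed by one of several expanders, goes back to Ilmanen \cite{Ilmanen}. In \cite{BB} Biernat and Bizo\'n studied it by formal and numerical methods for corotational maps between round spheres. They found several continuations after unstable shrinkers, but only one after the generic blowup. One might therefore hope for uniqueness at least for generic smooth data. Our main result shows that this fails. To our knowledge it also gives the first proof that a smooth initial map on a closed manifold of dimension at least three can have two solutions obeying the monotonicity formula.

\begin{thm}\label{mainthm}
Every closed four-manifold $N$ admits a smooth metric with the following property. For every closed Riemannian three-manifold $X$ there is a nonempty set $\mathcal U\subset C^\infty(X,N)$, open in the $C^4$ topology, such that each $u_0\in\mathcal U$ has two solutions $u_\pm$ of \eqref{flow} on $X\times[0,\infty)$ with $u_\pm(0)=u_0$. More precisely, there are $p\in X$ and $T>0$ such that:
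\begin{enumerate}
\item $u_+$ and $u_-$ are smooth away from the single point $(p,T)$.
\item They are stationary weak solutions (Definition \ref{statdef}). In particular they satisfy the local energy identity and Struwe's monotonicity formula.
\item $u_+(t)=u_-(t)$ for $t\le T$, while $u_+(t)\neq u_-(t)$ for every $t>T$.
\item In suitable normal coordinates at $p$, the maps $y\mapsto u_\pm(\sqrt{|T-t|}\,y,t)$ converge in $C^\infty_{\rm loc}$ to $U$ as $t\uparrow T$, and to $E_\pm$ as $t\downarrow T$, where $U$ and $E_\pm$ are the solitons of Theorem \ref{solitonthm}.
\end{enumerate}
\end{thm}

No symmetry is assumed of $X$ or $u_0$. Taking the product of $X$ with another closed manifold gives nonuniqueness from smooth data in every dimension above three, although not for an open set of data.

The relevant functional for maps $v:\R^3\to N$ is
\[
\FF_{x_0,t_0}(v)=t_0(4\pi t_0)^{-\frac32}\int_{\R^3}|dv|^2e^{-\frac{|x-x_0|^2}{4t_0}}\,dx,
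\]
whose stability theory was developed in \cite{Zhang,BKS}. The role of $\FF$-stability is that a stable shrinker attracts an open set of flows, all of which then arrive at the \emph{same} cone. It is therefore enough to make this one cone ambiguous.

\begin{thm}\label{solitonthm}
There is a metric $h$ on $\Omega=S^3\times(\text{an open interval})$ admitting a conical shrinker $U$ and conical expanders $E_+,E_-$, all defined on $\R^3$ and asymptotic to the same cone $\Phi$, such that:
\begin{enumerate}
\item $U$ is strictly $\FF$-stable, and $E_\pm$ are strictly stable (Definition \ref{stabdef}).
\item $E_+(0)\neq E_-(0)$, and an isometry of $\Omega$ fixes $U$ and exchanges $E_+$ with $E_-$.
\item There is a compact set $\KK=\{\Theta\le c\}\subset\Omega$, with $\Theta$ strictly convex on $\KK$, such that $\{\Theta<c\}$ is contractible and contains the closures of the images of $E_\pm$.
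\end{enumerate}
\end{thm}

Thus neither linear stability nor any geometric invariant of the expanders can single out one continuation.

We have borrowed several ideas. Our shrinker uses the ansatz of Glogi\'c, Kistner and Sch\"orkhuber \cite{GKS}, who fitted a rotationally symmetric target to an explicit profile in dimensions at least four. Stable self-similar blowup under corotational perturbations is proved there and in \cite{BDS,AKS,Wit}, whereas we need to control all perturbations. The topological argument in \S\ref{formation} is in the tradition of \cite{MZ,Stolarski}. The construction in \S\ref{continuation} is modeled on the desingularization of cones by stable expanders in \cite{GS}, and the use of a convex function follows \cite{DL}.

Some natural questions remain. Our target metric is specially built and is not analytic, and we make no claim about round spheres. We also do not know whether the Ginzburg-Landau approximation of \cite{ChenStruwe} selects one of $u_\pm$.

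The paper is organized as follows. In \S\ref{solitons} we set up the second variation for shrinkers and expanders. In \S\ref{stability} we prove $\FF$-stability of an explicit shrinker, and in \S\ref{expanders} we construct the expanders and prove Theorem \ref{solitonthm}. Next, in \S\ref{formation}, we show that the shrinker attracts an open set of flows on $X$. We continue these flows and prove Theorem \ref{mainthm} in \S\ref{continuation}.

\section{\texorpdfstring{$\FF$}{F}-functional and solitons}\label{solitons}

\subsection{Background}

We regard $\Omega$ as an annulus in $\R^4$. All of our maps take values in $\Omega$, so that they can be added and subtracted, and
\[
\TT(u)=\Delta u+\Gamma(u)(\N u,\N u),
\]
where $\Gamma$ denotes the Christoffel symbols of $h$. The following is the usual strengthening of the notion of weak solution (compare \cite{CLL,Feldman}).

\begin{defn}\label{statdef}
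A weak solution $u\in H^1_{\rm loc}$ of \eqref{flow} is \emph{stationary} if, for all smooth functions $\phi$ and spatial vector fields $Y$ with compact support in $X\times(0,\infty)$,
\begin{align*}
\iint\Big(|\del_tu|^2\phi+\ip{\del_tu,du(\N\phi)}-\tfrac12|du|^2\del_t\phi\Big)&=0,\\
\iint\Big(\ip{\del_tu,du(Y)}+\sum_i\ip{du(e_i),du(\N_{e_i}Y)}-\tfrac12|du|^2\dv Y\Big)&=0.
\end{align*}
\end{defn}

The first equation is the local energy identity. The two together are all that is used in deriving the monotonicity formula of \cite{Struwe88,ChenStruwe}.

For $y\in\R^3$ we write $\rho=|y|$, $\omega=y/\rho$, $\ip y=(1+\rho^2)^{1/2}$ and $D=\rho\,\del_\rho$. In this section upper signs refer to shrinkers and lower signs to expanders.

\begin{defn}
A smooth map $v:\R^3\to\Omega$ is a \emph{shrinker}, respectively an \emph{expander}, if
\[
S(v):=\TT(v)\mp\tfrac12dv(y)=0,
\]
that is, if $v(x/\sqrt{\mp t})$ solves \eqref{flow}. It is \emph{conical} if its image is relatively compact, $|\del^kv|\le C_k\ip y^{-k}$ for all $k$, and $|v-\Phi|\le C\rho^{-2}$ for a map $\Phi:\R^3\setminus\{0\}\to\Omega$ which is smooth and homogeneous of degree zero.
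\end{defn}

\subsection{Second variation operator}

Solitons are the critical points of $\int|dv|^2e^{\mp\rho^2/4}$ under compactly supported variations. For shrinkers this is a multiple of $\FF_{0,1}$. Let $L$ be minus the linearization of $S$ at a conical soliton $v$. Then
\[
LV=-\Delta V\pm\tfrac12\N_yV-\mathcal RV,\qquad \mathcal RV=\sum_iR^h(V,\del_iv)\del_iv,\qquad|\mathcal R|\le C\ip y^{-2},
\]
with covariant derivatives taken in $v^*T\Omega$. The associated quadratic form is
\[
Q(V)=\int_{\R^3}\big(|\N V|^2-\ip{\mathcal RV,V}\big)e^{\mp\rho^2/4}.
\]
We write $L^2$ and $H^1$ for the spaces with weight $e^{\mp\rho^2/4}$. For either sign $H^1$ embeds compactly in $L^2$, so $L$ is self-adjoint with discrete spectrum $\mu_1\le\mu_2\le\cdots$. The next lemma is the analogue of the eigenform identities of \cite{CM,KS}.

\begin{lemma}\label{eigen}
For $\zeta\in\R^3$ and $A\in\mathfrak{so}(3)$ one has, pointwise,
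\[
L(dv(y))=\mp dv(y),\qquad L(dv(\zeta))=\mp\tfrac12dv(\zeta),\qquad L(dv(Ay))=0.
\]
\end{lemma}

\begin{proof}
The soliton equation gives $S(v(\lambda\,\cdot))=\pm\frac12(\lambda^2-1)\,dv_{\lambda y}(\lambda y)$, as well as $S(v(\cdot+\lambda\zeta))=\pm\frac\lambda2\,dv_{y+\lambda\zeta}(\zeta)$ and $S(v(e^{\lambda A}\cdot))=0$. Differentiate at $\lambda=1$ in the first case and at $\lambda=0$ in the others.
\end{proof}

For a shrinker these fields lie in $H^1$. If it is an immersion they span a space of dimension seven.

\begin{defn}\label{stabdef}
An immersed conical shrinker is \emph{strictly $\FF$-stable} if $\mu_8>0$, so that the fields of Lemma \ref{eigen} account for all eigenvalues $\mu\le0$. A conical expander is \emph{strictly stable} if $\mu_1>0$.
\end{defn}

\subsection{Corotational solitons}

Consider for now a three-dimensional target $d\sigma^2+G(\sigma)g_{S^2}$, and set $\varpi=\rho^2e^{\mp\rho^2/4}$. A map $v=(\sigma(\rho),\omega)$ is a soliton if and only if
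\begin{equation}\label{ode}
(\varpi\sigma')'=\varpi\rho^{-2}G'(\sigma).
\end{equation}
Let $Y$ run through an orthonormal basis of spherical harmonics, $-\Delta_{S^2}Y=\ell Y$ with $\ell\in\{0,2,6,\dots\}$. Let $J$ be rotation by a right angle in $TS^2$.

\begin{lemma}\label{sectors}
The fields $a(\rho)Y\del_\sigma+c(\rho)\N Y$ and $c(\rho)J\N Y$ decompose $H^1$ orthogonally with respect to both $Q$ and the $L^2$ product. On them $Q$ equals, respectively,
\begin{align*}
Q_\ell(a,c)&=\int_0^\infty\Big(a'^2+\ell Gc'^2+\frac{(\ell+G'')a^2-2\ell G'ac+\ell(\ell-2)Gc^2}{\rho^2}\Big)\varpi\,d\rho,\\
\widetilde Q_\ell(c)&=\int_0^\infty\ell G\Big(c'^2+\frac{(\ell-2)c^2}{\rho^2}\Big)\varpi\,d\rho.
\end{align*}
The field $dv(y)$ corresponds to $\ell=0$, $a=\rho\sigma'$, and $dv(\zeta)$ corresponds to $\ell=2$, $(a,c)=(\sigma',1/\rho)$.
\end{lemma}

\begin{proof}
For $V=\alpha\del_\sigma+\beta$, with $\beta$ tangent to $S^2$, consider the variation $(\sigma+\lambda\alpha,\exp_\omega\lambda\beta)$. The coefficient of $\lambda^2$ in the energy density is
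\[
|\N\alpha|^2+G|\del_\rho\beta|^2+\rho^{-2}\Big(G''\alpha^2+2G'\alpha\dv_{S^2}\beta+G\big(|\N^{S^2}\beta|^2-|\beta|^2\big)\Big).
\]
For $\beta=\N Y$ or $J\N Y$ we have $\int|\beta|^2=\ell$ and $\int|\N^{S^2}\beta|^2=\ell^2-\ell$. The divergence is $-\ell Y$ in the first case and zero in the second. The result follows.
\end{proof}

We will use repeatedly the elementary inequality
\begin{equation}\label{ground}
\int q\,a'^2\geq-\int\frac{(q\phi')'}{\phi}\,a^2,
\end{equation}
valid for $a$ compactly supported in an interval on which $q>0$ and $\phi\neq0$. The difference of the two sides is $\int q\phi^2((a/\phi)')^2$. Fields with compact support in $\R^3\setminus\{0\}$ are dense in $H^1$. So the lower bounds for $Q$ obtained from \eqref{ground} extend to $H^1$, provided $a$ is required to vanish at any interior zero of $\phi$.

\section{\texorpdfstring{$\FF$}{F}-stability of an explicit shrinker}\label{stability}

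In this section $\varpi=\rho^2e^{-\rho^2/4}$. For $0<b\le1$ set
\begin{equation}\label{explicit}
\sigma(\rho)=\frac{\rho}{\sqrt{b+\rho^2}},\qquad G(\sigma)=\sigma^2-\frac{10+b}8\sigma^4+\frac12\sigma^6.
\end{equation}
Then $G>0$ for $\sigma>0$, and $d\sigma^2+Gg_{S^2}$ is smooth at $\sigma=0$. With $s=\sigma^2$ we have
\[
G'=\sigma\big(2-(5+\tfrac b2)s+3s^2\big),\qquad G''=2-(15+\tfrac{3b}2)s+15s^2,\qquad G'(1)=-\tfrac b2.
\]
Let $\PP a=-\rho^2\varpi^{-1}(\varpi a')'=-D^2a-Da+\frac{\rho^2}2Da$. From $D\sigma=\sigma(1-s)$ and $\rho^2(1-s)=bs$ we get
\begin{equation}\label{powers}
\PP\sigma^k=\sigma^k\Big(-k(1-s)\big(k+1-(k+2)s\big)+\tfrac12bks\Big).
\end{equation}
For $k=1$ this reads $\PP\sigma=-G'$, which is \eqref{ode}. Thus $U=(\sigma(\rho),\omega)$ is an immersed conical shrinker, with cone $\Phi=(1,\omega)$.

\begin{prop}\label{shrinkerstable}
For $b$ sufficiently small, $U$ is strictly $\FF$-stable.
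\end{prop}

\begin{proof}
By the min-max principle it suffices to impose seven linear conditions under which $Q(V)>0$ for $V\ne0$. We treat the summands of Lemma \ref{sectors} in four steps. When we set $b=0$ below, this refers only to the polynomial $G$, which then satisfies
\[
G=sp,\qquad p=1-\tfrac54s+\tfrac12s^2,\qquad G'=\sigma(1-s)(2-3s).
\]

\smallskip
\noindent\textbf{Step 1: the forms $\widetilde Q_\ell$.} These are positive for $\ell\geq6$. For $\ell=2$ they are positive once we impose $c(1)=0$. This uses three conditions.

\smallskip
\noindent\textbf{Step 2: $Q_\ell$ for $\ell\geq6$.} The terms without derivatives form a positive definite expression in $(a,c)$ if $(\ell+G'')(1-\frac2\ell)G>G'^2$. It is enough to check this for $\ell=6$. When $b=0$ we have $p\geq(1-s)^2$ and $p>0$, hence
\[
\tfrac23(6+G'')\frac Gs-\frac{G'^2}s\geq p\Big(\tfrac23(6+G'')-(2-3s)^2\Big)=p\big(\tfrac43+2s+s^2\big)>0
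\]
for $s\in[0,1]$. The left side is a polynomial in $s$ and $b$, so it stays positive for small $b$.

\smallskip
\noindent\textbf{Step 3: $Q_0$.} By \eqref{powers},
\[
(\PP+G'')\sigma=\sigma^3(12s-10-b),\qquad(\PP+G'')\sigma^3=\sigma^3(12s-10).
\]
The polynomial $12s^2-(22+b)s+10$ changes sign on $[0,1]$, so it has a root $s_0\in(0,1)$. For $\phi=\sigma(s_0-s)$ we find $(\PP+G'')\phi=12(1-s_0)s\,\phi$. We impose the single condition that $a$ vanish where $s=s_0$. Then \eqref{ground} gives
\[
Q_0(a)\geq12(1-s_0)\int s\,a^2\rho^{-2}\varpi\,d\rho.
\]

\smallskip
\noindent\textbf{Step 4: $Q_2$.} The function $G'$ has exactly one zero $\sigma_*$ in $(0,1]$. We impose that $c$ vanish where $\sigma=\sigma_*$, which uses the last three conditions. Let
\[
c_*=\int_\sigma^{\sigma_*}\frac{d\xi}{G(\xi)},\qquad I=2+G''-2G'c_*.
\]
Then $c_*$ and $G'$ have the same sign, and by \eqref{ode}, $-(\varpi Gc_*')'=(\varpi\sigma')'=\varpi\rho^{-2}G'$. We apply \eqref{ground} with $q=\varpi G$ and $\phi=c_*$, and use $4|G'ac|\le2(G'/c_*)c^2+2G'c_*a^2$. This yields
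\begin{equation}\label{reduced}
Q_2(a,c)\geq\int\big(a'^2+I\rho^{-2}a^2\big)\varpi\,d\rho.
\end{equation}

We claim that when $b=0$ one has $I\geq-\frac7{32}$ on $[0,1]$. Here $\sigma_*^2=\frac23$ and $2+G''=4-15s+15s^2\geq\frac14$. For $s\geq\frac23$ we have $G\geq\frac14$, so $|c_*|\le4(1-\sigma_*)<1$. Also $|G'|\le\frac1{12}$ there, and therefore $I>0$. For $s\le\frac23$ we use
\[
\frac1G-\frac1s-\frac54=\frac{s(17-10s)}{16p}\in\Big[0,\frac{5s}3\Big].
\]
The upper bound is equivalent to $29-70s+40s^2\geq0$, which holds on $[0,\frac23]$. We write the integral of $1/G-1/s$ over $[\sigma,\sigma_*]$ as the difference of the integrals over $[0,\sigma_*]$ and $[0,\sigma]$. Since $1/\sigma_*=\frac32\sigma_*$, we obtain
\[
\sigma c_*\le1+\sigma\sigma_*\Big(\frac54+\frac{10}{27}-\frac32\Big)-\frac54s\le1+\frac\sigma{10}-\frac54s\le\frac{21}{20}-\frac65s.
\]
Consequently
\[
I\geq4-15s+15s^2-2(1-s)(2-3s)\Big(\frac{21}{20}-\frac65s\Big)=-\frac7{32}+\Big(s-\frac14\Big)^2\Big(\frac{36}5s+\frac3{10}\Big),
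\]
which proves the claim.

The functions $G'/\sigma$ and $\sigma c_*$, and hence $I$, are continuous in $(\sigma,b)$ on $[0,1]\times[0,1]$. Moreover $I=4$ at $\sigma=1$, $b=0$. So for small $b$ we have $I\geq-\frac{15}{64}$ everywhere, and $I\geq3$ wherever $\rho^2\geq\frac1{99}$. Now let $\nu=\rho^2/(1+\rho^2)$ and $\phi=\nu^{-1/4}$. Formula \eqref{powers}, with $b=1$ and $k=-\frac12$, gives
\[
\PP\phi/\phi=\tfrac14(1-5\nu+3\nu^2)\geq\tfrac14-\tfrac54\nu.
\]
Thus $I+\PP\phi/\phi\geq\frac1{64}-\frac1{80}>0$ if $\nu\le\frac1{100}$, and $I+\PP\phi/\phi\geq2$ otherwise. By \eqref{ground} and \eqref{reduced}, $Q_2(a,c)>0$ if $a\neq0$. Finally, $Q_2(0,c)=2\int Gc'^2\varpi$ is positive for $c\ne0$, because $c$ has a zero. The result follows.
\end{proof}

From now on we fix such a $b$, small enough that also $|(\sqrt G)'(1)|<1$.

\section{Two stable expanders}\label{expanders}

In this section we close up the target of \S\ref{stability} by a convex cap, and find a stable expander in this cap. We then split the expander in two, using one extra dimension. Here $\varpi=\rho^2e^{\rho^2/4}$.

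\subsection{An expander in a convex cap}

Since $G'(1)<0$, there is $\delta\in(0,\frac12)$ with $-1<(\sqrt G)'<0$ on $[1-\delta,1+\delta]$. Redefine $G$ for $\sigma>1+\delta$ so that $-1\le(\sqrt G)'<0$ until $G$ vanishes at some $\sigma_1$, with slope $-1$ near $\sigma_1$. Then $d\sigma^2+Gg_{S^2}$ is a smooth metric on $S^3$. Set
\[
\psi=\sigma_1-\sigma,\qquad H(\psi)=G(\sigma),\qquad\psi_\infty=\sigma_1-1,\qquad\psi_1=\psi_\infty+\delta.
\]
Thus $H=\psi^2$ near $0$, and
\begin{equation}\label{cap}
H'>0,\qquad H'^2\le4H\qquad\text{on }(0,\psi_1].
\end{equation}

\begin{lemma}\label{shoot}
There is a conical expander $E=(\psi(\rho),\omega)$ with $\psi'>0$ and $\psi(\infty)=\psi_\infty$. In particular its cone is $\Phi$.
\end{lemma}

\begin{proof}
We use a shooting argument, as in \cite{GR}. For this proof only, change $H'$ beyond $\psi_\infty$ so that it is positive and eventually constant. Near $\psi=0$ equation \eqref{ode} is linear, and for each $\lambda>0$ it has a smooth odd solution $\psi_\lambda=\lambda\rho+O(\rho^3)$. This continues to all $\rho$ and satisfies
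\begin{equation}\label{integral}
\rho^2\psi_\lambda'=\int_0^\rho H'(\psi_\lambda(\xi))\,e^{(\xi^2-\rho^2)/4}\,d\xi.
\end{equation}
Hence $\psi_\lambda'>0$. Since $H'(\psi)\le C\min(1,\psi)$, we also have $\psi'_\lambda\le C\rho^{-3}\min(1,\psi_\lambda)$ for $\rho\geq1$, uniformly in $\lambda$. So $\psi_\lambda(\infty)$ is finite, depends continuously on $\lambda$, and tends to $0$ as $\lambda\to0$.

As $\lambda\to\infty$, the solution reaches a fixed small height at a radius $\rho_\lambda\to0$. Then \eqref{integral} gives $\rho^2\psi_\lambda'\geq c(\rho-\rho_\lambda)$ on $[\rho_\lambda,1]$, so $\psi_\lambda(1)\to\infty$. Therefore $\psi_\lambda(\infty)=\psi_\infty$ for some $\lambda$. This solution does not see the change in $H'$.

It remains to bound derivatives. The function $q=D\psi=O(\rho^{-2})$ solves $Dq+(1+\frac{\rho^2}2)q=H'(\psi)$. If $D^jq=O(\rho^{-2})$ for $j<k$, then applying $D^k$ gives $D(D^kq)+(1+\frac{\rho^2}2)D^kq=O(1)$. The integrating factor $\rho e^{\rho^2/4}$ then shows that $D^kq=O(\rho^{-2})$. The result follows by induction.
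\end{proof}

\begin{lemma}\label{expstable}
The expander $E$ is strictly stable.
\end{lemma}

\begin{proof}
Since the spectrum is discrete, it suffices to show that $Q(V)>0$ for $V\ne0$. We use Lemma \ref{sectors} with $H$ in place of $G$. The forms $\widetilde Q_\ell$ are positive, because a nonzero constant $c$ does not give an element of $L^2$. By Lemma \ref{eigen} and \eqref{ground} with $\phi=\rho\psi'$, we have $Q_0(a)\geq\int a^2\varpi$.

For $\ell=2$ let $(a_0,c_0)=(\psi',1/\rho)$. Lemma \ref{eigen} says that
\[
-\frac{(\varpi a_0')'}\varpi+\frac{(2+H'')a_0-2H'c_0}{\rho^2}=\frac{a_0}2,\qquad-\frac{(\varpi Hc_0')'}\varpi-\frac{H'a_0}{\rho^2}=\frac{Hc_0}2.
\]
We apply \eqref{ground} to $a$ and to $c$, and use $4H'|ac|\le2H'(a^2c_0/a_0+c^2a_0/c_0)$. This gives $Q_2(a,c)\geq\frac12\int(a^2+2Hc^2)\varpi$.

For $\ell=2k^2\geq6$,
\[
Q_\ell(a,c)-Q_2(a,kc)=\int\Big(2(k^2-1)a^2-4k(k-1)H'ac+4k^2(k^2-1)Hc^2\Big)\rho^{-2}\varpi\,d\rho.
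\]
The integrand is nonnegative if $H'^2\le2(k+1)^2H$, which holds by \eqref{cap}.
\end{proof}

\subsection{Splitting the expander}

\begin{proof}[Proof of Theorem \ref{solitonthm}]
Let $\Omega=S^3\times(-2\psi_1,2\psi_1)$, with last coordinate $z$. Choose a smooth function $Z(\rho)>0$ which is constant for $\rho\le1$ and equal to $\int_\rho^\infty\varpi^{-1}$ for $\rho\geq2$. Then $f=\rho^2\varpi^{-1}(\varpi Z')'$ is supported in $[1,2]$. For a smooth function $A$ supported in $(1,2)$ set
\[
q=A\,(D\psi)^2+(DZ)^2,\qquad B=\frac q2+\int_0^\rho\Big(1+\frac{\xi^2}2\Big)q(\xi)\,\frac{d\xi}\xi.
\]
We have $B=0$ for $\rho\le1$. For $\rho\geq2$ we have $\frac12Dq=-(1+\frac{\rho^2}2)q$, so $B$ is constant there. We take $A$ to be the multiple of a fixed nonnegative bump function for which this constant is zero. Through the profile of Lemma \ref{shoot} we regard $A,B,f,Z$ as functions of $\psi$. The first three are compactly supported in $(0,\psi_\infty)$.

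Choose $\kappa(\sigma)\geq0$, not identically zero and supported in $(0,\frac12)$. Choose an even function $\vartheta\in C_c^\infty(\R)$ with $\vartheta(\xi)=\xi-1$ near $\xi=1$. For small $\eta>0$ define
\[
h=dz^2+(1+\kappa z^2)\big(d\sigma^2+Gg_{S^2}\big)+\eta^2A\,d\psi^2+\eta^2\Big(B+fZ\,\vartheta\Big(\frac z{\eta Z}\Big)\Big)g_{S^2},
\]
and let
\[
E_\pm=(\psi(\rho),\,\omega,\,z=\pm\eta Z(\rho)).
\]
We regard $U$ as a map into $\{z=0\}$. The reflection $z\mapsto-z$ is an isometry, and (2) is clear.

The slice $\{z=0\}$ is totally geodesic, and the terms involving $\eta$ vanish near $\{\sigma\le1\}$. Hence $U$ is still a shrinker. For $V$ tangent to the slice,
\[
Q(V+\nu\del_z)=Q(V)+\int\big(|\N\nu|^2+\kappa|dU|^2\nu^2\big)e^{-\rho^2/4}.
\]
The last term is positive for $\nu\ne0$, so $U$ is strictly $\FF$-stable by Proposition \ref{shrinkerstable}.

Near the closure of the image of $E_+$ the metric $h$ coincides with
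\[
h_\eta=(1+\eta^2A)\,d\psi^2+dz^2+K g_{S^2},\qquad K=H+\eta^2B+\eta f\,(z-\eta Z).
\]
Let $\Upsilon=(\psi,\eta Z)$ be the profile curve of $E_+$ in the $(\psi,z)$-plane. The expander equation is
\[
\N_DD\Upsilon+(1+\tfrac{\rho^2}2)D\Upsilon=\N K.
\]
Its inner product with $\del_z$ holds by the definition of $f$. Its inner product with $D\Upsilon$ reads
\[
D\big(\tfrac12|D\Upsilon|^2-K(\Upsilon)\big)+(1+\tfrac{\rho^2}2)|D\Upsilon|^2=0,
\]
where $|D\Upsilon|^2=(D\psi)^2+\eta^2q$ and $K(\Upsilon)=H+\eta^2B$. The terms without $\eta$ cancel because $E$ is an expander, and the others cancel by the definition of $B$. Since $\del_z$ and $D\Upsilon$ are independent, $E_+$ is an expander. It is conical with cone $\Phi$.

At $\eta=0$ the metric $h_\eta$ is a product. A normal variation $\nu\del_z$ then contributes $\int|\N\nu|^2e^{\rho^2/4}$ to $Q$, so Lemma \ref{expstable} gives $Q(V)\geq c\|V\|^2_{H^1}$. As $\eta\to0$ we have $h_\eta\to h_0$ in $C^2$ and $E_+\to E$ uniformly in $C^1$. The coefficients of $Q$ therefore converge uniformly, and $E_+$ is strictly stable for small $\eta$. By reflection the same holds for $E_-$. This proves (1).

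Finally let $\Theta=\psi^2+z^2$ and $\KK=\{\Theta\le\psi_1^2\}$. By \eqref{cap}, $\Theta$ is strictly convex on $\KK$ for the product metric. On $\KK$ we have $\kappa=0$, and $h$ differs from the product metric by $O(\eta)$ in $C^1$. Thus (3) holds for small $\eta$.
\end{proof}

\section{Formation of the singularity}\label{formation}

In this section we show that $U$ attracts an open set of flows on $X$. From here on the singular time is placed at $t=0$.

\subsection{Preliminary estimates}

Rescaling $X$ only rescales time, so we assume that its injectivity radius exceeds $4$. An orthonormal frame $e$ at a point $p$ determines normal coordinates $x$ on $B_4=B_4(p)$. Let $d$ be a nondecreasing $1$-Lipschitz function of the distance to $p$, smooth away from $p$, equal to $|x|$ on $B_2$ and constant outside $B_3$. Set
\[
r=(d^2+|t|)^{1/2},\qquad|t|\le1.
\]
Fix a cutoff function $\chi$ on $\R^3$, equal to $1$ on $B_1$ and supported in $B_2$. All estimates below are uniform in the frame $e$.

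\begin{lemma}\label{regularity}
Let $u$ solve \eqref{flow} smoothly on $X\times[t_0,t_1]$, where $0\notin[t_0,t_1]$, with values in a fixed compact subset of $\Omega$. Suppose that $r|\N u|\le C'$ throughout, and that $r^j|\N^ju|\le C'$ at time $t_0$ for $j\le k+1$. Then $r^j|\N^ju|\le C$ for $j\le k$, with $C$ independent of $t_0$ and $t_1$.
\end{lemma}

\begin{proof}
Given $(x,t)$, the function $r$ is comparable to $r_0=r(x,t)$ on the cylinder $B_{r_0/4}(x)\times[\max(t_0,t-r_0^2/16),t]$. After rescaling this cylinder to unit size, $u$ solves a heat equation with bounded right side. The $L^p$ and Schauder estimates, up to the initial time if necessary, give the result.
\end{proof}

Suppose that $\bar u$ has relatively compact image and satisfies $r^j|\N^j\bar u|\le C_j$ for all $j$. Let $\EE=\del_t\bar u-\TT(\bar u)$ be its error. If $u$ solves \eqref{flow} and $w=u-\bar u$ is small, then
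\begin{equation}\label{weq}
(\del_t-\Delta)w=\LL w+\NN-\EE,\qquad\LL w=2\Gamma(\bar u)(\N\bar u,\N w)+(\del_w\Gamma)(\bar u)(\N\bar u,\N\bar u),
\end{equation}
where $|\NN|\le Cr^{-2}(|w|+r|\N w|)^2$. Absorbing the gradient term, we obtain
\begin{equation}\label{subsol}
(\del_t-\Delta)|w|^2\le Cr^{-2}|w|^2+r^2|\NN-\EE|^2.
\end{equation}
We also record two consequences of the bounds $r^j|\N^jw|\le C$, $j\le3$. First, by interpolation,
\begin{equation}\label{interp}
r|\N w|(x,t)\le C\Big(\sup_{B_{r/4}(x)}|w(\cdot,t)|\Big)^{2/3}.
\end{equation}
Second, the metric of $X$ is $\delta_{ij}+O(|x|^2)$, with Christoffel symbols $O(|x|)$. So replacing it by the Euclidean metric on $B_2$ changes each term of \eqref{weq} by a bounded amount.

\subsection{Trapping near the shrinker}

By Theorem \ref{solitonthm}(3) there is a smooth map $\varphi:\R^3\setminus\{0\}\to\{\Theta<c\}$ which equals $\Phi$ on $B_2$ and is constant outside $B_3$. For small $t<0$ define, in the coordinates of the frame $e$,
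\[
\bar u_e(x,t)=\varphi(x)+\chi(x)\big(U(x/\sqrt{-t})-\Phi(x)\big),
\]
extended by a constant to $X$. This equals $U(x/\sqrt{-t})$ on $B_1$. It satisfies $r^j|\N^j\bar u_e|\le C_j$ and $|\EE|\le C$.

Fix $\gamma\in(0,\frac12)$ with $\gamma/2<\mu_8$, where $\mu_8>0$ is the eighth eigenvalue of $U$. Let $\Pi$ be the $L^2$ projection onto the span of the first seven eigenfields. Given a solution $u$, set
\[
w=u-\bar u_e,\qquad\tau=-\log(-t),\qquad W(y,\tau)=(\chi w)(\sqrt{-t}\,y,t),\qquad\xi(t)=(-t)^{-\gamma/2}\,\Pi W.
\]
We write $|\xi|$ for the $L^2$ norm of $\xi$.

\begin{lemma}\label{trap}
Given $\Lambda$, there is $C$ such that the following holds for all sufficiently small $\eps$. Let $t_0\in[-2\eps^2,-\frac12\eps^2]$, and let $u$ be a smooth solution on $[t_0,t_1]$, $t_0\le t_1<0$, such that
\begin{equation}\label{initial}
r^j|\N^jw|\le\Lambda\eps r^\gamma\quad\text{at time }t_0,\text{ for }0\le j\le4.
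\end{equation}
If $|\xi|\le\eps$ on $[t_0,t_1]$, then
\[
|w|\le C\eps r^\gamma\quad\text{and}\quad r|\N w|\le1\qquad\text{on }X\times[t_0,t_1].
\]
If moreover $|\xi(t_1)|=\eps$, then $\frac d{dt}|\xi|>0$ at $t_1$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $\Lambda$ but not on $\eps$. By continuity it suffices to assume that
\begin{equation}\label{boot}
|w|\le\eps^{9/10}r^\gamma,\qquad r|\N w|\le1,
\end{equation}
and to improve both inequalities. Lemma \ref{regularity} and \eqref{interp} give $r|\N w|\le C\eps^{3/5}r^{2\gamma/3}$. This improves the second inequality, and shows that $|\NN|\le C\eps^{6/5}r^{\gamma-2}$.

We first estimate $W$ in $L^2$. On $B_2\setminus B_1$ all terms in the equation for $\chi w$ are bounded. On $B_1$ we use \eqref{weq}, with the Euclidean metric at the cost of a bounded error. We find that $\del_\tau W+LW=F$, where pointwise
\[
|F|\le C|t|\big(\eps^{6/5}|t|^{\gamma/2-1}+1\big)\le C\eps^{6/5}e^{-\gamma\tau/2}.
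\]
Since $L\le0$ on the range of $\Pi$,
\[
\frac12\frac d{d\tau}|\xi|^2\geq\frac\gamma2|\xi|^2-C\eps^{6/5}|\xi|,
\]
which gives the last assertion of the lemma. Since $L\geq\mu_8>\gamma/2$ on the kernel of $\Pi$, and $\|W\|\le C\eps e^{-\gamma\tau/2}$ initially by \eqref{initial}, we also get $\|(1-\Pi)W\|\le C\eps e^{-\gamma\tau/2}$. Thus $\|W\|\le C\eps e^{-\gamma\tau/2}$. Now apply the mean value inequality to \eqref{subsol} on cylinders of radius $\sqrt{|t|}$, using \eqref{initial} when they meet the initial time. For each fixed $R$ this gives
\begin{equation}\label{inner}
|w|\le C_R\,\eps|t|^{\gamma/2}\qquad\text{where }d^2\le R^2|t|.
\end{equation}

On the complementary region $\mathcal D=\{d^2\geq R^2|t|\}$ we use a barrier. For $R\geq1$ we have $d\le r\le2d$ on $\mathcal D$, so \eqref{subsol} gives
\[
(\del_t-\Delta-C_0d^{-2})|w|^2\le C_0\big(\eps^2d^{2\gamma-2}+d^{2\gamma}\big),
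\]
with $C_0$ independent of $R$. For $M\geq C_0$ let
\[
\mathcal V=M\eps^2\big(d^{2\gamma}+\tfrac12R^2\,t\,d^{2\gamma-2}\big)+C_0(t-t_0)d^{2\gamma}.
\]
On $\mathcal D$ we have
\[
\tfrac12M\eps^2d^{2\gamma}\le\mathcal V\le3M\eps^2d^{2\gamma},\qquad|\Delta\mathcal V|+C_0d^{-2}\mathcal V\le C_1M\eps^2d^{2\gamma-2},
\]
with $C_1$ independent of $R$ and $M$. Fix $R^2=2(C_1+1)$. Then
\[
(\del_t-\Delta-C_0d^{-2})\mathcal V\geq M\eps^2d^{2\gamma-2}+C_0d^{2\gamma}.
\]
By \eqref{initial} and \eqref{inner} we can choose $M$, independent of $\eps$, so that $|w|^2\le\mathcal V$ on the parabolic boundary of $\mathcal D$. The maximum principle gives $|w|^2\le\mathcal V$ on $\mathcal D$. Hence $|w|\le C\eps r^\gamma$ everywhere, which improves \eqref{boot}.
\end{proof}

\subsection{Choosing the base point}

We now eliminate the seven modes in the range of $\Pi$ by varying the base point, the singular time and the frame. The initial map itself is not changed.

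\begin{prop}\label{blowup}
Fix a frame $e$ and let $\eps$ be sufficiently small. Let $\mathcal U$ be the set of smooth maps with $\|u_0-\bar u_e(\cdot,-\eps^2)\|_{C^4}<\eps^2$. For each $u_0\in\mathcal U$ there are a frame $e'$ and a time $t_0<0$ such that the solution with $u(t_0)=u_0$ exists on $[t_0,0)$ and satisfies, in the frame $e'$,
\[
|u-\bar u_{e'}|\le C\eps r^\gamma,\qquad r^k|\N^ku|\le C_k\quad\text{for all }k.
\]
Here $C$ is independent of $\eps$, while $C_k$ may depend on $u_0$.
\end{prop}

\begin{proof}
For $a=(\zeta,\theta,A)\in\R^3\times\R\times\mathfrak{so}(3)$ let $\mathcal Ma=dU(\zeta+\frac\theta2y+Ay)$. By strict $\FF$-stability, $\mathcal M$ is an isomorphism onto the range of $\Pi$. Let $\mathbb B=\{|\mathcal Ma|\le2\}$ and $\lambda=\eps^{1+\gamma}$. For $a\in\mathbb B$, obtain the frame $e_a$ by rotating $e$ by $\exp(\lambda A)$ and transporting it radially to the point with coordinates $\eps\lambda\zeta$. Start the flow from $u_0$ at time $t_a=-\eps^2(1+\lambda\theta)$, and define $w_a,W_a,\xi_a$ using the frame $e_a$.

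The transition from the coordinates of $e_a$ to those of $e$ is
\[
x\mapsto\eps\lambda\zeta+\exp(\lambda A)x+\mathsf r(x),\qquad\mathsf r(0)=0,\quad\|\mathsf r\|_{C^5}\le C\eps\lambda.
\]
At time $t_a$ we have $r\geq\eps/2$, and $\eps^2=o(\lambda)$. It follows that $r^j|\N^jw_a|\le C\lambda$ for $j\le4$. So \eqref{initial} holds with $\Lambda$ independent of $\eps$, $a$ and $u_0$. Furthermore, at this time
\[
W_a(y)=U\big(y+\lambda(\zeta+\tfrac\theta2y+Ay)\big)-U(y)+o(\lambda)=\lambda\big(\mathcal Ma+o(1)\big)
\]
locally uniformly in $y$ as $\eps\to0$, and $|W_a|\le C\lambda$. Therefore, uniformly in $a$ and $u_0$,
\begin{equation}\label{degree}
\xi_a(t_a)=\eps\big(\mathcal Ma+o(1)\big).
\end{equation}

By Lemma \ref{trap} the flow continues smoothly as long as $t<0$ and $|\xi_a|\le\eps$. Suppose that for every $a\in\mathbb B$ there is a first time $t_a^*\in[t_a,0)$ with $|\xi_a|\geq\eps$. The last assertion of Lemma \ref{trap} and continuous dependence on the data show that $t_a^*$ is continuous in $a$. Thus $a\mapsto\xi_a(t_a^*)$ is continuous and nowhere zero on $\mathbb B$. On $\del\mathbb B$ we have $t_a^*=t_a$ by \eqref{degree}, and the map is homotopic to $\eps\mathcal M$ through nonvanishing maps. This contradicts Brouwer's theorem. Hence for some $a$ we have $|\xi_a|<\eps$ on $[t_a,0)$, and Lemmas \ref{trap} and \ref{regularity} give the result.
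\end{proof}

\section{Continuation past the singularity}\label{continuation}

In this section we flow out of the singular map along either expander. The difficulty is that the data differ from the cone by a term of polynomial size, which does not lie in the space weighted by $e^{\rho^2/4}$. We therefore first convert stability into an inequality with a bounded weight.

\begin{lemma}\label{weight}
Let $E$ be a conical expander with $Q\geq0$, and let $\beta>0$. There is a smooth function $\mathsf m$ on $\R^3$, with $1\le\mathsf m\le C$, such that for all compactly supported $W$,
\[
\int\ip{W,LW}\mathsf m\,dy\geq-\beta\int|W|^2\mathsf m\,dy.
\]
\end{lemma}

\begin{proof}
For large $R$ choose $\phi(\rho)$ with $\phi=0$ on $[0,R]$, $0\le\phi'\le\rho/4$, and $\phi'=\rho/4$ for $\rho\geq R+1$. Set $\mathsf m=e^{\rho^2/4-2\phi}$ and $V=e^{-\phi}W$. Choose $\chi_1^2+\chi_2^2=1$, with $\chi_1$ supported in $B_R$, $\chi_2=0$ on $B_{R/2}$, and $|\N\chi_i|\le C/R$. Integration by parts gives
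\[
\int\ip{W,LW}\mathsf m=Q(\chi_1V)+Q(\chi_2V)-\int\big(\phi'^2+|\N\chi_1|^2+|\N\chi_2|^2\big)|V|^2e^{\rho^2/4}.
\]
The first term is nonnegative. For the second we use $|\mathcal R|\le CR^{-2}$ on the support of $\chi_2$, together with the inequality
\[
\int|\N\widetilde V|^2e^{\rho^2/4}\geq\int\Big(\frac{\rho^2}{16}+\frac34\Big)|\widetilde V|^2e^{\rho^2/4},
\]
which comes from expanding $\int|\N(e^{\rho^2/8}\widetilde V)|^2\geq0$. Since $\phi'^2\le\chi_2^2\rho^2/16$, the total is at least $-CR^{-2}\int|W|^2\mathsf m$. The result follows for large $R$.
\end{proof}

\begin{prop}\label{forward}
Let $E$ be a conical expander with cone $\Phi$ and $Q\geq0$, and let $0<\theta<\frac12$. Let $u^*:X\setminus\{p\}\to\Omega$ be smooth with relatively compact image, and suppose that
\begin{equation}\label{conedata}
|\N^j(u^*-\Phi)|\le C_j|x|^{\theta-j}\qquad\text{on }B_2,\text{ for all }j\geq0.
\end{equation}
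Then there is a smooth solution $u$ of \eqref{flow} on some $X\times(0,T_1]$ with $r^k|\N^ku|\le C_k$ for all $k$. It satisfies $|u-\bar u|\le Ct^{\theta/2}$, where
\[
\bar u(x,t)=u^*(x)+\chi(x)\big(E(x/\sqrt t)-\Phi(x)\big)-\chi(x/\sqrt t)\big(u^*(x)-\Phi(x)\big).
\]
\end{prop}

\begin{proof}
On $B_1$ we have $\bar u=E(x/\sqrt t)+(1-\chi(x/\sqrt t))(u^*-\Phi)$. So $\bar u$ is smooth for small $t>0$, and on $B_1$
\begin{equation}\label{close}
\big|\N^j\big(\bar u-E(x/\sqrt t)\big)\big|\le C_jr^{\theta-j},\qquad\big|\del_t\big(\bar u-E(x/\sqrt t)\big)\big|\le Cr^{\theta-2}.
\end{equation}
Where $d\geq t^{1/4}$ we have $|\bar u-u^*|\le Ct^{1/2}$. Hence, as $t\to0$, the image of $\bar u$ lies within distance $o(1)$ of the union of the images of $E$ and $u^*$. We also have $r^j|\N^j\bar u|\le C_j$, $|\del_t\bar u|\le Cr^{-2}$ and $|\EE|\le Cr^{\theta-2}$.

For small $t_*>0$ let $u$ be the solution with $u(t_*)=\bar u(t_*)$, and let $w=u-\bar u$. Constants below are independent of $t_*$. Suppose that on some interval $[t_*,t_1]$, with $t_1\le T_1$,
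\begin{equation}\label{boot2}
|w|\le t^{3\theta/8},\qquad r|\N w|\le1.
\end{equation}
Lemma \ref{regularity} and \eqref{interp} give $r|\N w|\le Ct^{\theta/4}$, and so $|\NN|\le Cr^{\theta-2}$. They also give $|\del_tw|\le Cr^{-2}$, so that $|w|\le Ct$ outside $B_{1/2}$.

Let $\tau=\log t$ and $W(y,\tau)=(\chi w)(\sqrt t\,y,t)$. By \eqref{close}, replacing $\bar u$ with $E(x/\sqrt t)$ in the coefficients of $\LL$ changes $\LL w$ by $O(r^{\theta-2})$. The errors due to $\chi$ and to the metric of $X$ are bounded. Therefore, with $L$ the operator of $E$,
\[
\del_\tau W+LW=F,\qquad|F|\le Ce^{\theta\tau/2}\ip y^{\theta-2}.
\]
The function $\ip y^{\theta-2}$ is square integrable on $\R^3$ because $\theta<\frac12$. Let $\|\cdot\|_{\mathsf m}$ be the norm given by Lemma \ref{weight} with $\beta=\theta/4$. Then
\[
\frac d{d\tau}\|W\|_{\mathsf m}\le\frac\theta4\|W\|_{\mathsf m}+Ce^{\theta\tau/2}.
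\]
Since $W$ vanishes initially, $\|W\|_{\mathsf m}\le Ce^{\theta\tau/2}$. In other words, $t^{-3/2}\int_{B_1}|w|^2\le Ct^\theta$. The mean value inequality for \eqref{subsol}, on cylinders of radius $\sqrt t/4$, now gives $|w|\le Ct^{\theta/2}$ on $B_{1/2}$, and hence on $X$.

If $T_1$ is small, both inequalities in \eqref{boot2} have been improved. So the solution exists on $[t_*,T_1]$ and satisfies the stated estimates uniformly in $t_*$. A subsequential limit as $t_*\to0$ is the required solution.
\end{proof}

For the last step we need the $\eps$-regularity theorem of \cite{Struwe88,ChenStruwe}, in the following form. Let $u$ be a smooth solution between closed manifolds on $[T_1,T')$, and let $\mathcal G$ be the backward heat kernel of $X$ centered at $(x_0,T')$. If
\begin{equation}\label{epsreg}
\liminf_{\varrho\to0}\int_{T'-4\varrho^2}^{T'-\varrho^2}\int_X|du|^2\mathcal G=0,
\end{equation}
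then $|du|$ is bounded near $(x_0,T')$.

\begin{proof}[Proof of Theorem \ref{mainthm}]
Embed the annulus $\Omega$ in a coordinate ball of $N$. Give $N$ any metric which agrees with $h$ on a neighborhood of $\KK\cup(S^3\times\{0\})$. Let $\mathcal U$ be as in Proposition \ref{blowup}, and let $u_0\in\mathcal U$. We work in the frame $e'$ provided by that proposition, based at $p$.

\smallskip
\noindent\textbf{The singular time.} The bounds $r^k|\N^ku|\le C_k$ show that $u$ extends smoothly to $t=0$ away from $p$. The limit $u^*$ satisfies $|u^*-\varphi|\le C\eps d^\gamma$. So for small $\eps$ its image is relatively compact in $\{\Theta<c\}$. Interpolating with the bounds on higher derivatives gives \eqref{conedata} with $\theta=\gamma/2$. The same estimates show that $u(\sqrt{-t}\,y,t)\to U(y)$ in $C^\infty_{\rm loc}$.

\smallskip
\noindent\textbf{Two continuations.} Apply Proposition \ref{forward} to $u^*$, once with $E_+$ and once with $E_-$. We get solutions $u_\pm$ for small $t>0$, with $u_\pm(\sqrt t\,y,t)\to E_\pm(y)$ in $C^\infty_{\rm loc}$. Away from $p$ they are smooth up to $t=0$, where they equal $u^*$. Since the equation determines all time derivatives, they join smoothly to $u$ there. We set $u_\pm=u$ for $t\le0$. This gives (4).

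\smallskip
\noindent\textbf{Global existence.} For small $T_1>0$ the image of $u_\pm(T_1)$ lies in $\{\Theta<c\}$. While the image remains in $\KK$,
\[
(\del_t-\Delta)\Theta(u_\pm)\le-c_0|du_\pm|^2
\]
for some $c_0>0$. By the maximum principle it never leaves $\{\Theta<c\}$. Suppose that the solution were smooth only up to a finite time $T'>T_1$. Integrating the last inequality against $\mathcal G$ gives $\int_{T_1}^{T'}\int_X|du_\pm|^2\mathcal G<\infty$ for every $x_0$, which implies \eqref{epsreg}. So $|du_\pm|$ stays bounded and the solution extends past $T'$, a contradiction. This proves (1).

\smallskip
\noindent\textbf{Stationarity.} Near $(p,0)$ we have $|du_\pm|\le Cr^{-1}$ and $|\del_tu_\pm|\le Cr^{-2}$, and the set $\{r\le\varrho\}$ has volume $O(\varrho^5)$. Hence $u_\pm\in H^1_{\rm loc}$. The weak equation and the identities of Definition \ref{statdef} hold for test objects supported away from $(p,0)$. Multiplying a general test object by a parabolic cutoff at scale $\varrho$ produces errors of size $O(\varrho^{-4}\cdot\varrho^5)$. Letting $\varrho\to0$ proves (2).

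\smallskip
\noindent\textbf{Distinctness.} As $t\downarrow0$ we have $u_\pm(p,t)\to E_\pm(0)$, so $u_+(t)\ne u_-(t)$ for all small $t>0$. On any interval $[t_1,t_2]\subset(0,\infty)$ the difference $w=u_+-u_-$ satisfies $|(\del_t-\Delta)w|\le C(|w|+|\N w|)$. By backward uniqueness \cite{LM}, $w(t_2)=0$ would force $w(t_1)=0$. This proves (3). Translating time by $T=-t_0$ completes the proof.
\end{proof}

\end{document}
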